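# Logarithmic approximation for nearest neighbor search under edit distance and Fréchet distance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an $O(\log m)$-approximate nearest neighbor structure for $n$ strings of length at most $m$ under edit distance. For any fixed $\varepsilon>0$, it uses space $n^{1+\varepsilon}\mathrm{poly}(m)$ and answers queries in time $\mathrm{poly}(m)\log n$. The best previous factor with polynomial space and sublinear query time was $2^{O(\sqrt{\log m\log\log m})}$, due to Ostrovsky and Rabani (2005). The same method gives an $O(\log(md))$-approximate near neighbor structure for arbitrary $m$-vertex curves in $\mathbb R^d$, under the discrete or continuous Fréchet distance. Previous structures for curves with comparable space and query time had factor $O(m)$.

## 1. Introduction

Let $X$ be a set of $n\ge2$ objects in a metric space. A *$c$-approximate nearest neighbor* of a query $q$ is an element of $X$ whose distance from $q$ is at most $c$ times the minimum. In the *$(c,r)$-near neighbor* problem, the radius $r>0$ is fixed in advance. One must return an element within distance $cr$ whenever some element is within distance $r$. See [AIR] for a survey.

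For objects of size $m$, the goal is space $\mathrm{poly}(n,m)$ and query time $n^{1-\Omega(1)}\mathrm{poly}(m)$, ideally $\mathrm{poly}(m,\log n)$. For edit distance and Fréchet distance, it has been open whether these bounds allow an approximation factor polylogarithmic in $m$. We show that they do.

### Previous results

**Edit distance.** Ostrovsky and Rabani [OR] embed edit distance into $\ell_1$ with distortion $2^{O(\sqrt{\log m\log\log m})}$. Combined with search in $\ell_1$ [IM, KOR], this gives the best previous factor we know of. A recent preprint [OAI] shows that this distortion is optimal up to the constant in the exponent, so embedding edit distance into $\ell_1$ cannot give a polylogarithmic factor.

Indyk [I04] obtains a constant factor, but with space exponential in a power of $m$. Better bounds are also known for strings without repeated letters [AIK] and for small search radii [CGK, M].

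**Discrete Fréchet distance.**

- Indyk [I02] obtains factor $O((\log m+\log\log n)^{t-1})$ with space $O(m^2|U|)^{tm^{1/t}}n^{2t}$, where $U$ is the ground set.
- Filtser, Filtser and Katz [FFK] obtain factor $1+\varepsilon$ with space $n\cdot O(1/\varepsilon)^{md}$.
- With space and query time polynomial in $m$, the best factor we know of is $O(m)$ in fixed dimension, due to Driemel and Silvestri [DS].

**Continuous Fréchet distance.** Factor $O(m)$ with near-linear space is known in dimension one [DP]. The constant-factor structures [DP, BDNP, CH] need space or query time exponential in the number of query vertices.

### New results

Fix $\varepsilon\in(0,1]$. Polynomials written $\mathrm{poly}(\cdot)$ may depend on $\varepsilon$, including in their degree. Logarithms are binary. For strings we use a word RAM in which a letter fits in a word. For curves we use a real RAM. Queries, like data items, have size at most $m$.

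**Theorem 1.** For $n$ strings of length at most $m$, there are nearest neighbor structures for edit distance with space $n^{1+\varepsilon}\mathrm{poly}(m)$ and the following guarantees.

| | Approximation | Query time | Construction time |
|---|---|---|---|
| (a) | $O(\varepsilon^{-1}\log m)$ | $n^{\varepsilon}\mathrm{poly}(m)$ | $n^{1+\varepsilon}\mathrm{poly}(m)$ |
| (b) | $O(\varepsilon^{-2}\log m)$ | $\mathrm{poly}(m)\log n$ | $n^{2+\varepsilon}\mathrm{poly}(m)$ |

Structure (a) is deterministic. In (b), only the query algorithm is randomized, and it succeeds on each query with probability at least $2/3$.

**Theorem 2.** Consider $n$ polygonal curves with at most $m$ vertices in $(\mathbb R^d,\ell_\infty)$, under the discrete or continuous Fréchet distance. There is a deterministic $(c,r)$-near neighbor structure with
$$c=O(\varepsilon^{-1}\log(md)).$$
Its space and construction time are $n^{1+\varepsilon}\mathrm{poly}(m,d)$, and its query time is $\mathrm{poly}(m,d)\log n$. For the Euclidean norm, the same bounds hold with a randomized construction and success probability at least $2/3$ per query.

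### The idea, and credit

The idea that a query inherits structure from a nearby data item loosely follows the transfer principle of Conradi, van der Hoog, van der Horst and Ophelders [CHHO]. They show that, when comparing two curves, only one needs to be sparse ("$c$-packed"). The other inherits enough sparsity, because its pieces can be charged to the disjoint subcurves assigned to them by an optimal matching. The algorithm never needs to know that matching.

In our setting, the data set is analogous to the sparse side and the query to the arbitrary side. Our data is not assumed to be sparse, so we create the sparsity. For each block length we choose a small *dictionary*, such that any candidate word outside it improves on it for only a few data items.

The query then inherits a dichotomy. If some block of the query is much closer to an omitted word than to the dictionary, that word is also an improvement for the matched piece of the nearest neighbor. This confines the neighbor to a small subset of the data. Otherwise, the whole query is close to a dictionary word, whose answer is precomputed. The errors add over $O(\log m)$ block lengths instead of multiplying.

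We use no theorem of [CHHO] as a black box. The other ingredients have the following origins.

- Replacing blocks by stored words appears in [I02, I04].
- The sampling in Lemma 3 follows Clarkson [C] and Thorup and Zwick [TZ].
- The space analysis in Lemma 4 follows Indyk [I01].
- The reweighting in Section 3.3 is a form of multiplicative weights [LW].

## 2. Dictionaries

Throughout, let
$$k=2+\lceil4/\varepsilon\rceil\ge6.$$
In this section, $S$ is a set of data items with a probability distribution $\mu$. A *filter* is a subset of $S$, together with a name by which a query can refer to it.

### 2.1 Three lemmas

For a finite subset $A$ of an ordered set, a *gap* of $A$ is a maximal interval disjoint from $A$.

**Lemma 1 (quantiles).** Suppose each item has at most $p$ values from an ordered set, and let $0<\eta<1$. Write $G(I)$ for the set of items having a value in $I$. By sorting, we can find a set $A$ with $|A|\le p/\eta$ whose gaps $I$ satisfy
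$$\mu(G(I))\le\eta,\qquad \sum_I\mu(G(I))\le p.$$

*Proof.* Give each value the total mass of the items that have it. These masses sum to at most $p$. Scan the values in order, accumulating mass. Whenever the accumulated mass exceeds $\eta$, put the current value in $A$ and reset the accumulator. ∎

Now let $\rho$ be a pseudometric on a set of *words*. Suppose each item $x$ has at most $s$ associated words, called its *pieces*. For a word $w$ and a nonempty finite set of words $W'$, define
$$F(w,W')=\{x\in S:\ \rho(v,w)<\rho(v,W')\text{ for some piece }v\text{ of }x\}.$$

**Lemma 2 (inheritance).** Let $\emptyset\ne W'\subseteq W$ be finite. Let $u$ be any word, and let $w$ be a nearest word to $u$ in $W$. If $x$ has a piece $v$ with
$$\rho(u,W')-\rho(u,W)>2\rho(u,v),$$
then $x\in F(w,W')$.

*Proof.* We have $\rho(v,w)\le\rho(u,W)+\rho(u,v)<\rho(u,W')-\rho(u,v)\le\rho(v,W')$. ∎

**Lemma 3 (thinning).** For every nonempty finite $W$ and integer $t\ge1$, there is a nonempty $W'\subseteq W$ with $|W'|\le2t$ such that
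$$\sum_{w\in W}\mu(F(w,W'))\le\frac{s|W|}{t},\qquad \max_{w\in W}\mu(F(w,W'))\le\frac{s|W|}{t^2}.$$
It can be found deterministically with $|S|\,\mathrm{poly}(s,|W|,t)$ operations and distance evaluations.

*Proof.* For each piece $v$, order $W$ by distance from $v$, breaking ties arbitrarily. Draw $t$ words independently and uniformly from $W$, forming a set $T$. Let $N(v)$ be the number of words that precede the first member of $T$ in the order of $v$. Then
$$\mathbb E N(v)=\sum_{i=1}^{|W|}(1-i/|W|)^t\le |W|\int_0^1(1-y)^t\,dy\le |W|/t.$$
Hence $\Phi=\sum_x\mu(x)\sum_{v\text{ piece of }x}N(v)$ has expectation at most $s|W|/t$.

Fix the draws one at a time, each time minimizing the conditional expectation of $\Phi$. This expectation is explicit: if $N_0$ words precede all draws so far and $t'$ draws remain, the conditional expectation of $N(v)$ is $\sum_{i=1}^{N_0}(1-i/|W|)^{t'}$. We obtain a set $T$ with
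$$\sum_{w\in W}\mu(F(w,T))\le\Phi\le s|W|/t.$$

Form $W'$ by adding to $T$ the $t$ words with largest $\mu(F(w,T))$, or all words if $|W|\le t$. Enlarging $T$ only shrinks the filters. A word in $W'$ has an empty filter, and the filter of any other word has measure at most $\Phi/t$. ∎

### 2.2 The hierarchy

Suppose that each level $\ell=0,\dots,L$, where $L\ge1$, has a pseudometric space of words, in which each item has at most $s$ pieces. Suppose also that two words of level $\ell-1$ can be concatenated into a word of level $\ell$, with
$$\rho(uu',ww')\le\rho(u,w)\oplus\rho(u',w').\tag{1}$$
The operation $\oplus$ will be addition for edit distance and maximum for Fréchet distance.

Put $H=L(k+1)+1$, and take an integer $b\ge\max(2s,2H)$. Start with a nonempty set $D_0$ of at most $2b^k$ words of level $0$. For $\ell=1,\dots,L$, do the following.

1. Let $W_{\ell,0}=\{ww':w,w'\in D_{\ell-1}\}$.
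2. For $j=0,\dots,k$, obtain $W_{\ell,j+1}$ from $W_{\ell,j}$ by Lemma 3 with $t=b^{2k-j}$.
3. Let $D_\ell=W_{\ell,k+1}$.

By induction, $|W_{\ell,j}|\le2b^{2k+1-j}$ and $|D_\ell|\le2b^k$.

The filters of *stage* $(\ell,j)$ are the sets $F(w,W_{\ell,j+1})$ for $w\in W_{\ell,j}$. By Lemma 3 and $2s\le b$:

> $(*)$ A stage has at most $2b^{2k+1}$ filters. Their measures sum to at most $b^2$, and each has measure at most $b^{2-k}$.

There are $H-1$ stages, which leaves room for one more. Since $(k-2)\varepsilon\ge4$, any collection $\mathcal F$ made of at most $H$ stages satisfying $(*)$ has
$$|\mathcal F|\le b^{2k+2},\qquad \sum_{F\in\mathcal F}\mu(F)\le \frac{b^3}2,\qquad \sum_{F\in\mathcal F}\mu(F)^{1+\varepsilon}\le\frac12.\tag{2}$$

**Tests.** Let a query be formed from $2^L$ words of level $0$ by concatenation along a complete binary tree. Call the words at the nodes of this tree its *blocks*.

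For each block $u$ of level $\ell\ge1$ and each $j\in\{0,\dots,k\}$, define a *test*. Its *gain* is
$$\gamma_j(u)=\rho(u,W_{\ell,j+1})-\rho(u,W_{\ell,j})\ge0.$$
Its filter is $F(w,W_{\ell,j+1})$, where $w$ is a nearest word to $u$ in $W_{\ell,j}$. The gain and the name of the filter are computed from the word sets alone, without looking at $S$.

If $u$ has children $u_1,u_2$, then telescoping and (1) give
$$\rho(u,D_\ell)\le\bigl(\rho(u_1,D_{\ell-1})\oplus\rho(u_2,D_{\ell-1})\bigr)+\sum_{j=0}^k\gamma_j(u).\tag{3}$$

**Stored answers.** In both applications, data items are words of level $L$. For each $z\in D_L$ we store a nearest item $\mathrm{nn}(z)\in S$. For every query $q$ and every $x\in S$,
$$\rho(q,\mathrm{nn}(z))\le\rho(q,z)+\rho(z,x)\le2\rho(q,z)+\rho(q,x).\tag{4}$$

### 2.3 Filter trees

A *filter tree* has root $X$. At a node $S$, we construct filters for the uniform distribution on $S$. The nonempty filters are the children of $S$.

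**Lemma 4.** Suppose the filters at every node satisfy $\sum_F\mu(F)^{1+\varepsilon}\le3/4$. Then the tree has depth $O(\log n)$, and
$$\sum_{\text{nodes }S}|S|^{1+\varepsilon}\le4n^{1+\varepsilon}.$$

*Proof.* The sum over the nodes at depth $i$ is at most $(3/4)^in^{1+\varepsilon}$, and every node contributes at least $1$. ∎

In particular, if a node can be built in time $M|S|\log(2|S|)$, the whole tree takes time and space $O_\varepsilon(Mn^{1+\varepsilon})$.

## 3. Edit distance

Write $\mathrm{ed}$ for the unit-cost edit distance. It satisfies (1) with $\oplus=+$. We also use the following standard fact, obtained by cutting an optimal alignment. For any decomposition $q=u_1\cdots u_t$ and any string $x$, there is a decomposition $x=v_1\cdots v_t$ with
$$\sum_i\mathrm{ed}(u_i,v_i)=\mathrm{ed}(q,x).\tag{5}$$
Empty strings are allowed in both decompositions.

### 3.1 One node

Round $m$ up so that $m=2^L\ge2$. Words are strings. The pieces of an item are its substrings, including the empty one, so we can take $s=m^2$. Set $b=2(k+2)m^2$.

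Apply Lemma 1 to the letters of the items, with $p=m$ and $\eta=mb^{-k}$. Let $D_0$ consist of the resulting letters $A$ and the empty string. The gap filters $G(I)$ form one more stage satisfying $(*)$. Build the hierarchy from $D_0$. There are now $H=O(\varepsilon^{-1}\log m)$ stages, and (2) holds.

All stored words have length at most $m$. The word sets and stored answers therefore occupy $\mathrm{poly}(m)$ space, and the node is built in time $|S|\log(2|S|)\,\mathrm{poly}(m)$.

Split a query $q$ into $m$ blocks of level $0$, each a letter or empty. For each such block $u\notin D_0$, add a test with gain $\mathrm{ed}(u,D_0)=1$. Its filter is $G(I)$, where $I$ is the gap containing $u$.

There are at most $m(k+2)\le b$ tests in all. Let $\Gamma$ be their total gain. The node's *candidate* is $\mathrm{nn}(z)$, where $z$ is a nearest word to $q$ in $D_L$. The tests and the candidate are computed in $\mathrm{poly}(m)$ time.

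**Lemma 5.** Let $x\in S$ and $R=\mathrm{ed}(q,x)$.

1. The candidate is within distance $2\Gamma+R$ of $q$.
2. The tests whose filters do not contain $x$ have total gain at most $2HR$.

*Proof.* Applying (3) throughout the block tree gives $\mathrm{ed}(q,D_L)\le\Gamma$. The first claim follows from (4).

For the second claim, fix a stage. The blocks $u_i$ of its level partition $q$. Choose substrings $v_i$ of $x$ as in (5).

If the test of $u_i$ has gain greater than $2\,\mathrm{ed}(u_i,v_i)$, then its filter contains $x$. At positive levels this is Lemma 2. At level $0$ the inequality forces $v_i=u_i$, so $x$ contains that letter.

Thus the tests of this stage that miss $x$ have total gain at most $2\sum_i\mathrm{ed}(u_i,v_i)=2R$. Sum over the $H$ stages. ∎

### 3.2 Proof of Theorem 1(a)

Build the filter tree. The space and construction bounds follow from (2) and Lemma 4.

At each visited node, the query computes the candidate and recurses into the nonempty filters of all its tests. It returns the best candidate found.

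A child has at most a $b^{2-k}$ fraction of its parent's items, so the depth is at most $\log_b n/(k-2)$. The query enters at most $b$ children of each node. It therefore visits at most $2n^{1/(k-2)}\le2n^\varepsilon$ nodes.

Let $x$ be a nearest neighbor of $q$, at distance $R$. Consider a deepest visited node containing $x$. No test at this node has a filter containing $x$. By Lemma 5, $\Gamma\le2HR$, and the candidate is within distance $(4H+1)R$. ∎

### 3.3 Proof of Theorem 1(b)

To avoid branching, the query follows one random test. That test may miss the nearest neighbor, so we reweight items instead of discarding them.

**Construction.** Every node has $S=X$ and positive integer weights $\omega$ on $X$. All weights at the root are $1$. Apply Section 3.1 with $\mu=\omega/\omega(X)$. Give each filter the multiplier
$$\lambda(F)=\min\{\lfloor1/\mu(F)\rfloor,\ b^{2k+2}\},$$
taking the second value if $F$ is empty.

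The child for $F$ is obtained by multiplying the weights in $F$ by $\lambda(F)$. This at most doubles the total weight. Let $\Lambda$ be the product of the multipliers on the path from the root to a node. We build exactly the nodes with $\Lambda\le n^{1+\varepsilon}$, so weights have $O(\log n)$ bits.

After construction, we discard the weights and the contents of the filters. Each node keeps its word sets, stored answers and child pointers, which take $\mathrm{poly}(m)$ space.

Put $\kappa=(k-2)\log b\ge4/\varepsilon$. By $(*)$ and $k\ge6$,
$$2^\kappa\le\lambda(F)\le2^{4\kappa}.\tag{6}$$

**Size.** We have $1/\lambda(F)\le2\mu(F)+b^{-2k-2}$. By (2) and (6), every node satisfies
$$\sum_F\lambda(F)^{-1-\varepsilon}\le(b^3+1)\,b^{-4}\le\tfrac12.$$
Hence the sum of $\Lambda^{-1-\varepsilon}$ over all nodes is at most $2$. It follows that there are at most $2n^{(1+\varepsilon)^2}\le2n^{1+3\varepsilon}$ nodes. Each is built in time $n\log n\cdot\mathrm{poly}(m)$.

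**Query.** Start at the root. At each node, record the candidate, and stop if $\Gamma=0$. Otherwise choose a test with probability proportional to its gain, and step to the child for its filter. Stop if that child was not built. Return the best candidate recorded.

By (6), the number of steps is at most
$$T=1+(1+\varepsilon)(\log n)/\kappa.$$
The query time is therefore $\mathrm{poly}(m)\log n$.

**Correctness.** Let $x$ be a nearest neighbor, at distance $R$. Call a node *good* if $\Gamma\le200HR/\varepsilon$. By Lemma 5, the candidate of a good node is within distance $(400H/\varepsilon+1)R$. It suffices to show that the walk visits a good node with probability at least $2/3$.

Call a step a *miss* if its filter does not contain $x$. By Lemma 5, a step from a node that is not good is a miss with probability at most $\varepsilon/100$. The expected number of misses from such nodes is thus at most $\varepsilon T/100$.

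Consider a walk that visits no good node. It never sees $\Gamma=0$, so it ends by stepping to an unbuilt child. Let $N=\log\Lambda$ at that child, and let $f$ be the number of misses. Then $N>(1+\varepsilon)\log n$ and $N\ge\kappa$, so $T\le2N/\kappa$.

The walk has at most $N/\kappa$ steps, so the final total weight is at most $n2^{N/\kappa}$. By (6), the final weight of $x$ is at least $2^{N-4\kappa f}$. Therefore
$$N-4\kappa f\le\log n+N/\kappa<(1-\varepsilon/2)N+\varepsilon N/4.$$
This gives $f>\varepsilon N/(16\kappa)\ge\varepsilon T/32$. By Markov's inequality, such a walk occurs with probability at most $32/100<1/3$.

Running the construction with $\varepsilon/4$ in place of $\varepsilon$ gives the stated bounds. ∎

## 4. Fréchet distance

The continuous Fréchet distance is the least possible maximum distance between two points that traverse the two curves continuously and monotonically. In the discrete version, the points traverse the vertex sequences, and each step advances one or both by one vertex. Both distances are pseudometrics computable in polynomial time; see [AG] for the continuous case. We write $d_F$ for whichever is under discussion.

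Until Section 4.4, the norm is $\ell_\infty$. Scale so that $r=1$. Round $m$ and $d$ up to powers of two, adding zero coordinates as needed. Call a data curve $P$ *near* if $d_F(P,Q)\le1$, where $Q$ is the query.

**Proposition 6.** For a set $S$ of curves with the uniform distribution, we can build filters with $\sum_F\mu(F)^{1+\varepsilon}\le3/4$, and a set $D_L$ of $\mathrm{poly}(m,d)$ curves, in time $|S|\log(2|S|)\,\mathrm{poly}(m,d)$. Given $Q$, in time $\mathrm{poly}(m,d)$ we can either

- name a filter that contains every near curve of $S$, or
- find $z\in D_L$ with $d_F(Q,z)=O(\varepsilon^{-1}\log(md))$.

This implies Theorem 2 for $\ell_\infty$. Build the filter tree and apply Lemma 4. A query follows the named filters, reporting nothing if one is empty. If a near curve exists, it remains in the current node throughout. After $O(\log n)$ steps the second outcome occurs, and by (4), $\mathrm{nn}(z)$ is a valid answer.

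In this section we always apply Lemma 1 with $\eta=(8p)^{-\lceil1/\varepsilon\rceil}$. The resulting set has size $\mathrm{poly}(p)$, and its gap filters satisfy
$$\sum_I\mu(G(I))^{1+\varepsilon}\le p\eta^\varepsilon\le1/8.$$
We use at most two such families and one hierarchy. By (2), the total is at most $3/4$, as the proposition requires.

### 4.1 The hierarchy for curves, and the discrete case

Suppose we have a nonempty set $B\subset\mathbb R$ and some *marked* positions on each data curve, both of size $\mathrm{poly}(m,d)$. Put $L=\log(2md)$ and $D_0=B$.

- At a level $\ell\le\log d$, words are vectors in $\mathbb R^{2^\ell}$ under $\ell_\infty$. The pieces of a curve are the aligned blocks of $2^\ell$ coordinates of its marked points.
- At higher levels, words are sequences of points in $\mathbb R^d$, viewed as curves under $d_F$. The pieces of a curve are its subcurves between two marked positions, which may coincide.

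Inequality (1) holds with $\oplus=\max$. In the continuous case, concatenation adds a connecting edge to each curve. Match these two edges linearly; their endpoints already satisfy the bound.

Choose $b=\mathrm{poly}(m,d)$ with $b\ge\max(2s,2H,|B|)$, and build the hierarchy.

**Lemma 7.** Suppose we are given $\alpha$, $\beta$ and a curve $\hat Q=(q_1,\dots,q_{2m})$ such that:

1. Every coordinate of every $q_i$ is within $\alpha$ of $B$.
2. Every near curve $P$ has marked positions $t_1\le\dots\le t_{2m}$ with $d_F((q_i,\dots,q_j),P[t_i,t_j])\le\beta$ for all $i\le j$.

Then in time $\mathrm{poly}(m,d)$ we can name a filter containing every near curve, or find $z\in D_L$ with $d_F(\hat Q,z)\le\alpha+2\beta H$.

*Proof.* Compute all tests of $\hat Q$. By the second condition, every block is within $\beta$ of a piece of each near curve. If some gain exceeds $2\beta$, Lemma 2 shows that its filter contains every near curve. Otherwise (3) gives $d_F(\hat Q,D_L)\le\alpha+2\beta(k+1)L$. ∎

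**The discrete case.** Mark all vertices, and obtain $B$ by applying Lemma 1 to all vertex coordinates.

If some vertex coordinate of $Q$ is farther than $1$ from $B$, let $I$ be its gap. Every near curve belongs to $G(I)$, and we name this filter.

Otherwise, pad $Q$ to $2m$ vertices by repeating its last vertex. Lemma 7 applies with $\alpha=\beta=1$, taking $t_i$ to be any vertex matched to $q_i$ in an optimal alignment. This proves Proposition 6 for the discrete distance.

### 4.2 Straightening a continuous query

In the continuous case, a query vertex can be matched to the middle of a long data edge. We first replace the query by a curve whose vertices are better placed.

For a finite $E\subset\mathbb R$, define the *$E$-points* of a curve as follows. They are its vertices and, for every edge and every coordinate that is nonconstant on that edge, the points where that coordinate lies in $E$. A curve has at most $m+md|E|$ such points.

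Obtain $A$ by applying Lemma 1 to all vertex coordinates of the data. Put
$$A^\pm=\{a-6,\ a+6:a\in A\}.$$

**Lemma 8.** In time $\mathrm{poly}(m,d)$, we can either name a gap filter of $A$ containing every near curve, or compute a curve $\hat Q$ with $2m$ vertices such that $d_F(Q,\hat Q)\le4$ and each vertex $y$ of $\hat Q$ satisfies one of the following:

- (i) Every coordinate of $y$ is within $100$ of $A$.
- (ii) Every near curve has an $A^\pm$-point within $100$ of $y$.

*Proof.* An *$i$-run* is a maximal subcurve of $Q$ whose $i$-th coordinate stays at distance at least $2$ from $A$. That coordinate stays in a single gap $I$. There are $\mathrm{poly}(m,d)$ runs. The *chord* of a subcurve is the segment from its first point to its last.

Let $P$ be near. A subcurve of $P$ matched to the run also has its $i$-th coordinate in $I$. If this subcurve contains no vertex of $P$, it is a segment, and then the run is within Fréchet distance $2$ of its own chord.

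Consequently, if a run contains an endpoint of $Q$, or is farther than $2$ from its chord, every near curve belongs to $G(I)$. In that case we name $G(I)$.

Assume from now on that no such run exists. Then every $i$-run is within $2$ of its chord, and the $i$-th coordinates of both its ends are at distance exactly $2$ from $A$.

**Crossing claim.** Let $\sigma$ be the chord of a run, and suppose its extent in coordinate $h$ is at least half its length. Let $z\in\sigma$ have $z_h\in A^\pm$, and suppose both ends of $\sigma$ differ from $z$ by at least $4$ in coordinate $h$. Then every near curve $P$ has an $A^\pm$-point within $11$ of $z$.

Indeed, $P$ has a subcurve within Fréchet distance $3$ of $\sigma$. The part of $\sigma$ with $h$-coordinate in $[z_h-4,z_h+4]$ lies within $8$ of $z$. The part of $P$ matched to it lies within $11$ of $z$, and its ends are strictly on opposite sides of the hyperplane $x_h=z_h$. Its first point on that hyperplane is an $A^\pm$-point. This proves the claim.

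**Choosing cuts.** For each vertex $y$ of $Q$, we select one or two *cuts* on $Q$. If $y$ satisfies (i), select $y$. This includes both endpoints of $Q$, since they lie in no run.

Otherwise, some coordinate $y_i$ is farther than $100$ from $A$. Let $u$ be the $i$-run through $y$, let $\sigma$ be its chord, and let $h$ be a coordinate in which $\sigma$ has the largest extent. Fix a matching of cost at most $2$ between $u$ and $\sigma$, and let $y^\circ\in\sigma$ be matched to $y$.

Both ends of $\sigma$ are farther than $96$ from $y^\circ$. Along $\sigma$, distance equals the difference in coordinate $h$. There are two cases.

*Case 1: $y_h$ is within $50$ of $A$.* Then $\sigma$ has a point $z$ within $58$ of $y^\circ$ with $z_h\in A^\pm$. The crossing claim applies to $z$. Since $2+58+11<100$, the vertex $y$ satisfies (ii). Select $y$.

*Case 2: $y_h$ is farther than $50$ from $A$.* Take the part of $\sigma$ extending $40$ to each side of $y^\circ$. Let $u_0$ be a subcurve through $y$ matched to it. All of $u_0$ lies within $44$ of $y$, so $u_0$ is contained in the $h$-run $u'$ through $y$. Let $\sigma'$ be the chord of $u'$.

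The displacement between the ends of $u_0$ has norm at most $84$, and its $h$-component has absolute value at least $76$. So a subsegment of $\sigma'$ matched to $u_0$ has length at most $88$ and $h$-extent at least $72$. Hence the $h$-extent of $\sigma'$ is at least $72$, and at least half the length of $\sigma'$.

In particular, the two ends of $\sigma'$ have different $h$-coordinates. These must be $a+2$ and $a'-2$, where $(a,a')$ is the gap of $u'$. Apply the crossing claim at the points of $\sigma'$ with $h$-coordinates $a+6$ and $a'-6$. Each is within $8$ of the corresponding end, so both ends of $u'$ satisfy (ii). Select these two ends.

**The new curve.** Join the cuts in their order along $Q$, and repeat the last one to obtain exactly $2m$ vertices. This is $\hat Q$.

Consider the part of $Q$ between two consecutive cuts. If it has no interior vertex, it equals its chord. Otherwise, an interior vertex fell under Case 2. The part then lies inside that vertex's run $u'$, because both ends of $u'$ are cuts. It is therefore within $2$ of a segment, and so within $4$ of its own chord. Thus $d_F(Q,\hat Q)\le4$. ∎

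### 4.3 Proposition 6 for the continuous distance

Apply Lemma 1 a second time, now to all coordinates of the $A^\pm$-points of the data curves. Call the resulting set $B_0$, and put $B=A\cup B_0$. Mark the $B$-points of every data curve, and build the hierarchy of Section 4.1. The sets $A$ and $B$, and the number of marks per curve, are of size $\mathrm{poly}(m,d)$.

Given $Q$, apply Lemma 8. If it names a filter, we are done. Otherwise it returns $\hat Q$.

Suppose some coordinate of a vertex of $\hat Q$ is farther than $100$ from $B$. That vertex violates (i), so it satisfies (ii). Every near curve then has an $A^\pm$-point with a coordinate in the same gap of $B_0$. We name the filter of this gap.

In the remaining case, the first condition of Lemma 7 holds with $\alpha=100$. We check the second.

Let $P$ be near, and parametrize it by $\ell_\infty$ arc length. Fix a matching of cost at most $5$ between $\hat Q$ and $P$. Let $t'_1\le\dots\le t'_{2m}$ be positions matched to the vertices of $\hat Q$. Every coordinate of $P(t'_i)$ is within $105$ of $B$.

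There is a marked position within arc length $105$ of $t'_i$. To see this, take a coordinate of largest extent on the edge containing $t'_i$. Move along the edge so that this coordinate approaches its nearest value in $B$. Within distance $105$ we reach that value or a vertex, and either position is marked.

Let $t_i$ be the marked position nearest to $t'_i$, breaking ties toward the earlier one. Then the $t_i$ are nondecreasing, and $|t_i-t'_i|\le105$. Matching parameter intervals linearly gives
$$d_F(P[t'_i,t'_j],P[t_i,t_j])\le105.$$
So the second condition holds with $\beta=110$.

Lemma 7 now yields either a filter containing every near curve, or a word $z\in D_L$ with
$$d_F(Q,z)\le104+220H=O(\varepsilon^{-1}\log(md)).$$
This completes the proof of Proposition 6. ∎

### 4.4 The Euclidean norm

Let $K=(Cmd)^4$ for a sufficiently large constant integer $C$, and put $\theta=\sqrt{\ln K}$. Let $M$ be a $K\times d$ matrix of independent standard Gaussians. We map all curves by $M$ into $(\mathbb R^K,\ell_\infty)$.

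**No vector contracts much.** A standard Gaussian exceeds $\theta$ in absolute value with probability at least $K^{-2/3}$. So a fixed unit vector $v$ has $\|Mv\|_\infty<\theta$ with probability at most $\exp(-K^{1/3})$.

Take a union bound over a $(1/K)$-net of the unit sphere, of size at most $(3K)^d$. Also, by Markov's inequality, all rows of $M$ have Euclidean norm at most $K$, except with probability at most $d/K$. Thus, with probability at least $9/10$,
$$\|Mv\|_\infty\ge(\theta-1)\|v\|_2\quad\text{for all }v\in\mathbb R^d.$$
The same lower bound then holds for all Fréchet distances.

**A fixed near pair does not expand much.** Fix $P$ and $Q$ at Euclidean Fréchet distance at most $r$. A discrete alignment has at most $2m$ difference vectors. A continuous matching can be taken to be linear between at most $2m$ matched pairs, one for each vertex. In either case, convexity shows that it suffices to control at most $2m$ fixed vectors of length at most $r$.

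A standard Gaussian exceeds $2\theta$ in absolute value with probability at most $2K^{-2}$. Hence $d_F(MP,MQ)\le2\theta r$, except with probability at most $4m/K\le1/10$.

Apply the $\ell_\infty$ structure with radius $2\theta r$. The approximation factor grows by at most $2\theta/(\theta-1)\le3$, and $\log(mK)=O(\log(md))$. This completes the proof of Theorem 2. ∎

## 5. Limitations

The polynomials in $m$ and $d$ have large degree, and the degree grows as $\varepsilon$ decreases. The results therefore concern the usual regime for this problem, in which the number of objects is much larger than their size. We do not claim that the logarithmic factor is optimal. Whether edit distance admits a constant factor with polynomial space and sublinear query time remains open.

## References

- [AG] H. Alt, M. Godau. Computing the Fréchet distance between two polygonal curves. *IJCGA*, 1995.
- [AIK] A. Andoni, P. Indyk, R. Krauthgamer. Overcoming the $\ell_1$ non-embeddability barrier: algorithms for product metrics. SODA 2009.
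- [AIR] A. Andoni, P. Indyk, I. Razenshteyn. Approximate nearest neighbor search in high dimensions. arXiv:1806.09823.
- [BDNP] K. Bringmann, A. Driemel, A. Nusser, I. Psarros. Tight bounds for approximate near neighbor searching for time series under the Fréchet distance. SODA 2022.
- [C] K. Clarkson. Nearest neighbor queries in metric spaces. *Discrete Comput. Geom.*, 1999.
- [CGK] D. Chakraborty, E. Goldenberg, M. Koucký. Streaming algorithms for embedding and computing edit distance in the low distance regime. STOC 2016.
- [CH] S.-W. Cheng, H. Huang. Approximate nearest neighbor for polygonal curves under Fréchet distance. ICALP 2023; arXiv:2304.14643.
- [CHHO] J. Conradi, I. van der Hoog, T. van der Horst, T. Ophelders. Computing the Fréchet distance when just one curve is $c$-packed: a simple almost-tight algorithm. arXiv:2508.10537.
- [DP] A. Driemel, I. Psarros. ANN for time series under the Fréchet distance. WADS 2021.
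- [DS] A. Driemel, F. Silvestri. Locality-sensitive hashing of curves. SoCG 2017.
- [FFK] A. Filtser, O. Filtser, M. Katz. Approximate nearest neighbor for curves: simple, efficient, and deterministic. arXiv:1902.07562.
- [I01] P. Indyk. On approximate nearest neighbors under $\ell_\infty$ norm. *JCSS*, 2001.
- [I02] P. Indyk. Approximate nearest neighbor algorithms for Fréchet distance via product metrics. SoCG 2002.
- [I04] P. Indyk. Approximate nearest neighbor under edit distance via product metrics. SODA 2004.
- [IM] P. Indyk, R. Motwani. Approximate nearest neighbors: towards removing the curse of dimensionality. STOC 1998.
- [KOR] E. Kushilevitz, R. Ostrovsky, Y. Rabani. Efficient search for approximate nearest neighbor in high dimensional spaces. *SIAM J. Comput.*, 2000.
- [LW] N. Littlestone, M. Warmuth. The weighted majority algorithm. *Inform. Comput.*, 1994.
- [M] S. McCauley. Approximate similarity search under edit distance using locality-sensitive hashing. arXiv:1907.01600.
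- [OAI] OpenAI. Edit distance in $\ell_1$: matching bounds up to constants in the exponent. Preprint, September 2026, github.com/openai/math.
- [OR] R. Ostrovsky, Y. Rabani. Low distortion embeddings for edit distance. STOC 2005; *J. ACM*, 2007.
- [TZ] M. Thorup, U. Zwick. Approximate distance oracles. *J. ACM*, 2005.
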